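\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\def\C{\mathbb C}\def\oc{\hat{\mathbb C}}\def\HH{\mathbb H}
\def\cS{\mathcal S}\def\cP{\mathcal P}\def\cL{\mathcal L}\def\cT{\mathcal T}
\def\cM{\mathcal M}\def\cB{\mathcal B}\def\cF{\mathcal F}
\def\P{\mathrm P}\def\1{\mathbf 1}\def\dist{\operatorname{dist}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\a{\alpha}\def\b{\beta}\def\d{\delta}\def\e{\varepsilon}
\def\De{\Delta}\def\Th{\Theta}\def\om{\omega}\def\ka{\kappa}
\def\sg{\sigma}\def\vr{\varrho}\def\sms{\setminus}

\begin{document}

\title[Thermodynamical formalism without hyperbolicity]
{Thermodynamical Formalism without Hyperbolicity for Meromorphic
Functions of the Speiser Class}
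\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop the geometric thermodynamical formalism for transcendental
meromorphic functions with finitely many singular values, with no
assumption on the singular orbits. Above an exponent $\Th$ that can be
read off from one fibre of the function, the pressure is real-analytic
as long as it is positive, and there is a unique atomless conformal
measure and a unique, exponentially mixing, Gibbs state. One has
$\Th=1$ for all exponential, cosine, cosine-root and tangent maps and
for their compositions with polynomials. If the hyperbolic dimension
exceeds $\Th$, then the pressure is analytic at this dimension exactly
when the repelling cycles are uniformly repelling. The pressure of an
arbitrary exponential map has at most two phase transitions in
$(1,\infty)$.
\end{abstract}

\maketitle

\section{Introduction}

Gibbs states and a real-analytic pressure function lie behind most of
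what is known about the ergodic and fractal properties of holomorphic
maps. For transcendental functions they have been obtained by keeping
the singular orbits under control. Here we obtain them with no such
control. The singular values may be recurrent, may escape at any speed
or may have dense orbits, and there may be indifferent cycles. The main
idea is to work, instead of one Riemannian metric, with all the
cylindrical metrics $|dz|/|z-a|$ centred at postsingular points $a$.

Throughout, $f:\C\to\oc$ belongs to the Speiser class $\cS$. This means
that $f$ is transcendental, entire or meromorphic, and that the set $S$
of its finite critical and asymptotic values is finite. We write $J$
for the Julia set in the plane, $|f'|_\sg$ for the spherical derivative,
and
$$
\cL_t\phi(w)=\sum_{f(z)=w}|f'(z)|_\sg^{-t}\phi(z)
$$
for the transfer operator. Put $\cP_n=\C\cap\bigcup_{0\le k<n}f^k(S)$
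and $\cP=\bigcup_n\cP_n$. A point $w\in\C$ is \emph{good} if
$\log\dist(w,\cP_n)=o(n)$. The other points form a set of Hausdorff
dimension zero.

\subsection{Thermodynamical formalism}
After the work on the tangent and exponential families in
\cite{Ba,UZ1,UZ2}, Mayer and Urba\'nski \cite{MU1,MU2} built a general
theory for hyperbolic functions of finite order with rapid derivative
growth. They treated further hyperbolic entire functions in \cite{MU4};
see the survey \cite{MU5}. Beyond hyperbolicity, conformal and invariant
measures were studied for non-recurrent elliptic functions \cite{KU},
for exponential maps whose singular value escapes very fast
\cite{UZ3,UZ4}, and for sub-hyperbolic functions with polynomial
Schwarzian derivative \cite{MU3}. Inducing on nice sets \cite{Do} is
available when $\overline\cP$ does not contain $J$. For rational maps,
analyticity of the pressure and uniqueness of equilibrium states were
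proved by Przytycki and Rivera-Letelier \cite{PR} under a weak expansion
hypothesis.

For an arbitrary $f\in\cS$, Bara\'nski, Karpi\'nska and Zdunik
\cite{BKZ2} proved that the pressure
$$
\P(t)=\lim_{n\to\infty}\frac1n\log\cL_t^n\1(w)\in(-\infty,+\infty],
\qquad t>0,
$$
exists and is the same for all good $w$. They also proved that
$h=\inf\{t:\P(t)\le0\}$ is the hyperbolic dimension of $f$, that is, the
Hausdorff dimension of the radial Julia set $J_r(f)$. In \cite{BKZ3}
they constructed, for a large class of maps, a conformal measure at each
zero of $\P$. These results leave open whether $\P$ is differentiable
and whether Gibbs states exist, already for $\lambda e^z$.

We need only one quantity, which involves no iteration.

\medskip\noindent\emph{Exponent of uniform summability:} for
$w\in\C\sms S$ put
\begin{equation}\label{theta}
\Th=\Th(f)=\inf\Big\{t>1:\ \sup_{a\in\C}\sum_{f(z)=w}
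\big(1+|z-a|\,|f'(z)|\big)^{-t}<\infty\Big\}.
\end{equation}

\noindent This number does not depend on $w$. Let $\chi\ge0$ be the
infimum of $\frac1n\log|(f^n)'(z)|$ over all repelling periodic points
$z$, where $n$ is the period. The set
$$
I(f)=\{t>\Th:\ \P(t)>-(t-\Th)\chi\}
$$
turns out to be an open interval. It contains $(\Th,h)$. Below,
Lipschitz and H\"older continuity on $J$ refer to the spherical metric.

\begin{thm}\label{main}
Let $f\in\cS$ be arbitrary. Then $\P$ is finite on $(\Th,\infty)$ and
real-analytic on $I(f)$. For every $t\in I(f)$ the following hold.
\begin{itemize}
\item[(1)] There is a unique atomless $e^{\P(t)}|f'|_\sg^t$-conformal
probability measure $m_t$ on $J$, and a unique $f$-invariant probability
measure $\mu_t=\psi_tm_t$ absolutely continuous with respect to it.
These measures are equivalent, give full mass to $J_r(f)$, and have
Hausdorff dimension $t-\P(t)/\P'(t)>0$.
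\item[(2)] For every good $w\in J$ we have $0<\psi_t(w)<\infty$ and, for
every Lipschitz function $\phi$,
$$
e^{-n\P(t)}\cL_t^n\phi(w)\longrightarrow\psi_t(w)\int\phi\,dm_t
\quad\text{exponentially fast.}
$$
\item[(3)] For H\"older observables, $\mu_t$ has exponential decay of
correlations and satisfies the Central Limit Theorem (possibly with zero
variance).
\item[(4)] Let $\nu$ be an ergodic invariant probability measure on $J$
of positive Hausdorff dimension. Then $\frac1n\log|(f^n)'|_\sg$
converges in measure to a constant $\chi(\nu)\le\infty$. If
$0<\chi(\nu)<\infty$, then
$$
\mathrm h_\nu(f)-t\chi(\nu)\le\P(t),
$$
with equality if and only if $\nu=\mu_t$. Moreover
$\chi(\mu_t)=-\P'(t)>0$.
\end{itemize}
\end{thm}

In Section~\ref{examples} we show that $\Th=1$ for the entire functions
in $\cS$ that satisfy the balanced growth condition of \cite{MU1} on
their tracts. This gives the following.

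\begin{cor}\label{classical}
Let $f$ be any one of the functions
$$
\lambda e^z,\quad \lambda e^z+\lambda'e^{-z},\quad Q_1e^{Q},\quad
\lambda\sin Q,\quad\lambda\cos\sqrt Q,
$$
where $\lambda\ne0$, $\lambda'\in\C$, $Q_1\ne0$ is a polynomial and $Q$
is a non-constant polynomial. Then $h>1$ and $\P=+\infty$ on $(0,1)$.
The pressure is real-analytic on $(1,h)$, and (1)--(4) hold for all
$t\in(1,h)$.
\end{cor}

\subsection{The hyperbolic dimension}
Theorem~\ref{main} also decides what happens at the geometrically most
significant parameter $t=h$.

\begin{thm}\label{dichotomy}
Let $f\in\cS$ satisfy $h>\Th$. Then $\P$ is real-analytic at $h$ if and
only if $\chi>0$. In that case (1)--(4) hold at $t=h$, so that $\mu_h$
is an exponentially mixing invariant measure of dimension $h$. If
$\chi=0$, then $\P=0$ on $[h,\infty)$ and $h$ is the only point of
$(\Th,\infty)$ at which $\P$ is not analytic.
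\end{thm}

Both cases occur: $\chi>0$ for $e^z$ and $\chi=0$ for $2\pi ie^z$.

\subsection{The exponential family}
For exponential maps we can treat all $t>1$.

\begin{thm}\label{expo}
Let $f=\lambda e^z$ with any $\lambda\ne0$, and let $T$ be the set on
which $\P(t)/(t-1)$ attains its minimum over $(1,\infty)$. Then $T$ is
empty, a point, or an interval on which $\P$ is affine. On
$(1,\infty)\sms T$ the pressure is real-analytic and (1)--(4) hold. In
particular, $\P$ has at most two phase transitions in $(1,\infty)$.
\end{thm}

\begin{rem}
Theorem~\ref{main} says nothing about $t\le\Th$. For elliptic functions,
where $\Th=2$, this is a real restriction. Outside the exponential
family we also leave open the parameters to the right of $I(f)$ when
$\chi>0$.
\end{rem}

The proofs use a tower over the postsingular set. Such towers go back to
Hofbauer, and Makarov and Smirnov \cite{MS} used one for non-recurrent
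polynomial-like maps. The idea of taming the transfer operator by a
change of metric comes from \cite{MU1}. Our tower has random transitions
in place of a Markov partition, and each level carries its own
cylindrical metric. Following a singular orbit is then almost an
isometry, whatever this orbit does. The cost of leaving it is controlled
by \eqref{theta}, and a maximum principle makes this control uniform up
to the singular values (Section~\ref{fibres}).

\section{Generalities}

We refer to \cite{Bw} for the basic facts. The notation $A\preceq B$
means $A\le CB$ with $C$ independent of the variables, and $A\asymp B$
means $A\preceq B\preceq A$. Put
$$
X=\C\sms S,\qquad \vr(w)=\dist(w,S),\qquad \HH=\{\Re\xi>0\},\qquad
g^\#=\frac{|g'|}{1+|g|^2},
$$
and fix $r_0>0$ such that the discs $D(v,2r_0)$, $v\in S$, are disjoint.

All branches of $f^{-n}$ exist on any disc disjoint from $\cP_n$. Let
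$B\subset\oc$ be a disc with centre $v$ such that
$B\sms\{v\}\subset X$. Then every component $U$ of $f^{-1}(B)$ is simply
connected, and $f|_U$ is conformally equivalent either to
$\zeta\mapsto\zeta^d$ on the unit disc or to $\xi\mapsto e^{-\xi}$ on
$\HH$. In the second case $U$ is a \emph{tract}. Points of $X$ have
infinitely many preimages. We use the \emph{blow-up property}: if an open
set $U$ meets $J$ and $K\subset X$ is compact, then $f^n(U)\supset K$
for all large $n$. Since $f$ takes some value twice,
\begin{equation}\label{inj}
r\preceq1+|z|\quad\text{whenever $f$ is injective on }D(z,r).
\end{equation}

A measure $m$ is $e^{\P(t)}|f'|^t_\sg$-conformal if
$m(f(E))=e^{\P(t)}\int_E|f'|_\sg^t\,dm$ whenever $f$ is injective on the
Borel set $E$. A point $z\in J$ lies in $J_r(f)$ if, for infinitely many
$n$, a spherical disc of fixed radius about $f^n(z)$ pulls back
univalently to $z$. The set $J$ has positive dimension \cite{St}, so it
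contains good points.

By \cite[Theorem A]{BKZ2}, $\P$ is non-increasing, convex where finite,
and $\P(2)\le0$. Moreover $\P(t)$ is the supremum of the pressures of
the transitive isolated conformal repellers in $J$. The pressure of such
a repeller can be computed from its periodic orbits. Hence
\begin{equation}\label{slope}
\P(t)\ge-t\chi\quad\text{and}\quad \P(t+u)\le\P(t)-u\chi\qquad(t,u>0).
\end{equation}
In particular $I(f)$ is an interval and $\P(u)/u\to-\chi$ as
$u\to\infty$.

The next lemma is a version of Przytycki's connecting argument
\cite{Pr}, which is also used in \cite{BKZ2}.

\begin{lem}\label{chain}
There is $A=A(f)$ with the following property. Let $R\ge1$,
$0<\theta<1$ and $\P(u)<\infty$. For $n\ge1$ and $|w|\le R$, let $g$
range over the branches of $f^{-n}$ that are univalent on
$D(w,e^{-\theta n}/R)$. Then, with constants independent of $n$ and $w$,
$$
\sum_g g^\#(w)^u\preceq e^{n(\P(u)+uA\sqrt\theta)}
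\quad\text{and}\quad
\sup_g g^\#(w)\preceq e^{n(-\chi+2A\sqrt\theta)}.
$$
\end{lem}

\begin{proof}
If a branch $g$ is univalent on $D(z,r)$, then Koebe's theorems and
\eqref{inj} give $|\nabla\log g^\#(z)|\le C_0/r$ with $C_0=C_0(f)$. Fix
a good point $w_0$. The set $\cP_n$ has at most $N=n\#S$ points. By an
area count there is $w'\in D(w,e^{-\theta n}/2R)$ such that both $w'$
and $w_0$ are at distance at least $r=ce^{-2\theta n}$ from $\cP_n$. We
have $g^\#(w)\asymp g^\#(w')$.

Let $R'=R+1+|w_0|$. Join $w'$ and $w_0$ by segments to a point of
$D(0,R')$, measure the length of this curve in the metric
$|dz|/\dist(z,\cP_n)$, and average over the point. The segment issued
from $w_*\in\{w',w_0\}$ contributes at most an absolute constant times
the area integral
$$
\int_{D(w_*,2R')}\frac{dx\,dy}{|z-w_*|\,\dist(z,\cP_n)} .
$$
The disc $D(w_*,r/2)$ contributes $O(1)$ to this integral. The rest is
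covered by $L\le3\theta n+O(1)$ dyadic annuli. Let $N_j$ be the number
of points of $\cP_n$ in the $j$-th annulus and its two neighbours. After
rescaling this annulus to unit size, its part within distance $x<1/2$ of
$\cP_n$ has area $O(\min\{1,N_jx^2\})$. So it contributes
$O(1+\sqrt{N_j})$, and the total is $O(L+\sqrt{LN})$.

Thus some curve has length at most $A_0\sqrt\theta\,n+O(1)$, with
$A_0=A_0(f)$. Continuation along it maps our branches injectively to
branches at $w_0$, and changes $\log g^\#$ by at most $C_0$ times the
length. This gives the first estimate with $A=C_0A_0+1$. For the second
one, take $u$ so large that $\P(u)/u\le-\chi+A\sqrt\theta$.
\end{proof}

The set $\cP$ contains only finitely many cycles. We fix a repelling
periodic point $z_*$ whose cycle is disjoint from $\cP$.

\begin{lem}\label{back}
There is $r_1>0$ such that every $w\in X$ has a backward orbit
$(w_{-n})_{n\ge1}$ that lies in $\{\vr\ge r_1\}$ and converges to the
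cycle of $z_*$.
\end{lem}

\begin{proof}
We first find $R,r>0$ and a compact set $K_0\subset X$ such that every
$z$ with $|z|>R$ has a finite backward orbit in $\{\vr\ge r\}$ that ends
in $K_0$. If $f$ has a pole in $X$, take for $K_0$ a small closed disc
around it. Otherwise $f$ has finitely many poles, so by Iversen's
theorem it has a tract over $\infty$. The conformal map from $\HH$ onto
this tract tends to $\infty$ as $\Re\xi\to\infty$. By Koebe's theorem it
grows at most polynomially on $\{\Re\xi\ge1,\ |\Im\xi|\le\pi\}$. So, for
large $R$, every $z$ with $|z|>R$ has a preimage $z'$ with
$\vr(z')\ge1$ and $|z'|\le|z|/2$. Take $K_0=\{|z|\le R,\ \vr\ge1\}$.

Let $U$ be a small disc about $z_*$, on which the inverse branches along
the cycle contract and stay away from $S$. Take $N$ with
$f^N(U)\supset K_0$. A point $w\in X$ has infinitely many preimages of
large modulus, and a forward orbit contains at most two of them. So they
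lead back to infinitely many points of $K_0$. One of these is not in
$\cP_{N+1}$. Hence $w$ has a finite backward orbit in $X$ that ends in
$U$. This orbit persists for nearby $w$. Compactness gives $r_1$ for
$w\in K_0$, and the first paragraph extends the conclusion to all
$w\in X$.
\end{proof}

Finally, for $f(z)=w\in X$ and $a\in\C$ put
$$
s(z)=\frac{\vr(w)}{|f'(z)|},\qquad
\Sigma_t(a,w)=\sum_{f(z)=w}\Big(1+\frac{|z-a|}{s(z)}\Big)^{-t}.
$$
When $w$ moves by at most $\vr(w)/2$, Koebe's theorem shows that $z$
moves by $O(s(z))$ and that $s(z)$ changes by a bounded factor. So each
term of $\Sigma_t(a,w)$ changes by a factor that is bounded
independently of $a$. We call this the \emph{Harnack property}. It shows
that $\Th$ does not depend on $w$.

\section{Functions with exponent one}\label{examples}

\begin{prop}\label{one}
{\rm(a)} Let $f\in\cS$ be entire and suppose that, for some $\rho,R>0$,
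$$
|f'(z)|\asymp|z|^{\rho-1}|f(z)|\quad\text{whenever }|f(z)|>R.
$$
Then $\Th=1<h$, and $\P(t)=\infty$ for $t<1$.

{\rm(b)} If $f\in\cS$ and $F$ is rational and non-constant, then
$\Th(F\circ f)\le\Th(f)$.
\end{prop}

\begin{proof}
(a) Fix $w$ of large modulus. Each $z\in f^{-1}(w)$ determines a branch
$\Psi_z$ of $f^{-1}(we^\xi)$ on $\{\Re\xi\ge0,\ |\Im\xi|<1\}$ with
$\Psi_z(0)=z$. These branches have disjoint images, and
$|\Psi_z'|\asymp|\Psi_z|^{1-\rho}$. Let $1\le L\le c|z|^\rho$ with $c$
small. Then the image of $\{\Re\xi\le L\}$ has diameter
$O(L|z|^{1-\rho})$ and area $\asymp L|z|^{2-2\rho}$. Comparing areas, we
get
\begin{equation}\label{count}
\#\big(f^{-1}(w)\cap D(z,L|z|^{1-\rho})\big)\preceq L .
\end{equation}
Covering dyadic annuli by such discs gives
$\#(f^{-1}(w)\cap D(0,r))\preceq r^\rho$.

Now let $a\in\C$ and $L\ge1$, and consider the points $z\in f^{-1}(w)$
with $|z-a||z|^{\rho-1}\le L$. For a large constant $C$, only $O(L)$ of
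them have $|z|^\rho\le CL$. The others satisfy $|z-a|\le|z|/C$, so they
lie in one disc as in \eqref{count}, with a bounded multiple of $L$ in
place of $L$. Thus there are $O(L)$ such points, uniformly in $a$, and
$\Th=1$.

Every function with a tract over $\infty$ has $h>1$ \cite{BKZ1}. The
conformal map $\Psi$ from $\HH$ onto such a tract satisfies here
$|\Psi(\xi)|^\rho\preceq1+|\xi|$. So $w$ has distinct preimages $z_k$,
$k\ge2$, with $|z_k|^\rho\preceq k$. For large $k$, the point $z_k$ has
a preimage $z_k'$ with $|z'_k|^\rho\preceq\log k$. Then
$|(f^2)'(z'_k)|_\sg\preceq k(\log k)^{1+1/\rho}$, so
$\cL_t^2\1(w)=\infty$ for $t<1$. A good point has large preimages of
every order, whence $\P(t)=\infty$.

(b) A generic fibre of $F\circ f$ is a finite union of fibres of $f$
over points of $X$, and $|(F\circ f)'|\asymp|f'|$ on it.
\end{proof}

The functions in Corollary~\ref{classical} satisfy (a), with $\rho$
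equal to their order. So this corollary follows from Theorem~\ref{main}.
By (b) we also have $\Th=1$ for all functions $F(e^Q)$, in particular
for $\lambda\tan Q$.

\section{Uniform estimates on the fibres}\label{fibres}

From now on we assume $\Th<\infty$, since otherwise there is nothing to
prove.

\begin{prop}\label{uniform}
Let $t>\Th$.
\begin{itemize}
\item[(a)] $\Sigma_t(a,w)$ is bounded on $\C\times X$.
\item[(b)] For fixed $a\in\C$ and $r>0$, the sum of the terms of
$\Sigma_t(a,w)$ with $|z-a|\ge r$ tends to $0$ as $w$ tends to a point
of $S\cup\{\infty\}$.
\end{itemize}
\end{prop}

\begin{proof}
By the Harnack property it suffices to consider $w$ near a point
$v\in S\cup\{\infty\}$. Write $w=E(\xi)$, $\xi\in\HH$, where
$E(\xi)=v+r_0e^{-\xi}$ if $v$ is finite and $E(\xi)=Re^\xi$, with $R$
large, if $v=\infty$. Let $B=E(\HH)\cup\{v\}$ and $w_1=E(1)$. We may
assume $\Re\xi\ge1$.

For each component $U$ of $f^{-1}(B)$ there is a holomorphic map
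$\Psi:\HH\to U$ with $f\circ\Psi=E$. Either $\Psi$ is conformal, or
$\Psi(\xi)=\Psi_0(e^{-\xi/d})$ with $\Psi_0$ conformal on the unit disc.
By the Schwarz lemma and Koebe's theorem, for $z=\Psi(\xi)$,
\begin{equation}\label{SP}
s(z)\asymp|\Psi'(\xi)|\le2\dist(z,\partial U)/\Re\xi .
\end{equation}

(a) For $a\notin U$ put
$$
G_{U,a}(w)=\sum_{z=\Psi(\xi)\in U\cap f^{-1}(w)}
\Big|\frac{\Psi'(\xi)}{\Psi(\xi)-a}\Big|^t .
$$
On the circle $\Re\xi=1$ each quotient is at most $2$. By the Harnack
property, the maximum of $G_{U,a}$ on this circle is therefore at most a
constant times the part of $\Sigma_t(a,w_1)$ that comes from $U$.

We claim that this maximum bounds $G_{U,a}$ on all of $\Re\xi\ge1$. If
$U$ has finite degree, then $G_{U,a}$ is subharmonic and tends to $0$ at
$v$, so the claim holds. If $U$ is a tract, then $F=\log(\Psi-a)$ is
univalent on $\HH$. Hence $|F'(x+iy)|\le x^4|F'(1+iy)|$ for $x\ge1$. The
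series thus converges locally uniformly and $G_{U,a}=O((\Re\xi)^{4t})$.
The function $\log G_{U,a}$ is subharmonic, because the logarithm of
each term is harmonic. For every $\theta>0$ the subharmonic function
$\log G_{U,a}-\theta\Re\xi$ tends to $-\infty$ at $v$. The maximum
principle proves the claim. Summing over $U$, we get
\begin{equation}\label{outside}
\sum_{U\not\ni a}G_{U,a}(w)\preceq\Sigma_t(a,w_1)\preceq1 .
\end{equation}

It remains to treat the component $U$ that contains $a$, if there is
one. Let $a'\in\partial U$ be nearest to $a$, and put $l=|a-a'|$. If
$|z-a|\ge l/2$, then $|z-a'|\le3|z-a|$, so these terms are controlled by
\eqref{outside} with $a'$ in place of $a$. On $D(a,l/2)$ the map
$\Psi^{-1}$, respectively $\Psi_0^{-1}$, has bounded distortion. There
we have
$$
\frac{|z-a|}{s(z)}\asymp|\xi-\Psi^{-1}(a)|,\quad\text{respectively}\quad
\frac{|z-a|}{s(z)}\asymp\frac d{|\zeta|}\,|\zeta-\Psi_0^{-1}(a)|,
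\quad \zeta=\Psi_0^{-1}(z).
$$
The points $\xi$ form a progression of step $2\pi i$. The points
$d\zeta/|\zeta|$ are $d$ equally spaced points on a circle of radius
$d$. In both cases a disc of radius $L\ge1$ contains $O(L)$ of them.
Since $t>1$, the corresponding sum is uniformly bounded.

(b) All components $U$ omit a common point, so \eqref{SP} gives
$s(z)\preceq(1+|z|)/\Re\xi$. Hence $|z-a|/s(z)\succeq\Re\xi$ when
$|z-a|\ge r$. For $\Th<t'<t$ the sum in question is thus
$\preceq(\Re\xi)^{t'-t}\Sigma_{t'}(a,w)$, which tends to $0$ by (a).
\end{proof}

\section{The postsingular tower}\label{tower}

\subsection{Construction}
Fix $0<\e<1/4$. From now on constants may depend on $\e$, except in
expressions $O(\sqrt\e)$. For $a\in\cP$ put $\vr_a=\vr(a)$ if
$a\notin S$, and $\vr_a=r_0$ if $a\in S$. If $a$ is not a pole, let
$U_a$ be the component of $f^{-1}(D(f(a),\vr_{f(a)}))$ that contains
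$a$, and let $d_a$ be the degree of $f$ on $U_a$. An infinite orbit
meets $S$ only finitely often, so $d_a=1$ for all but finitely many $a$.
By Koebe's theorem there is $0<\d<1/2$ such that
\begin{equation}\label{central}
e^{-\e}d_a\le\frac{|f'(z)|\,|z-a|}{|f(z)-f(a)|}\le e^\e d_a
\quad\text{if }z\in U_a,\ 0<|f(z)-f(a)|<\d\vr_{f(a)}.
\end{equation}
We also take $\d$ so small that $\d r_0<r_1$, and that any orbit $(a_k)$
with $|a_k-f^k(z_*)|\le2\d\vr(f^k(z_*))$ for all $k\ge0$ has $a_0=z_*$.

The \emph{levels} of the tower are the points of $\cP$ and one extra
symbol $o$. The levels in $S\cup\{o\}$ are the \emph{root levels}. Each
level $\a$ has a centre $a_\a$ and a domain $W_\a\subset X$. For
$a\in\cP$ the centre is $a$ and $W_a=D(a,\d\vr_a)\sms\{a\}$. The centre
$a_o$ is any chosen point of $S$, and $W_o=\{\vr>\d r_0/4\}$. Note that
\begin{equation}\label{compare}
|w-a_\b|\preceq\vr(w)\text{ on }W_\b,\quad\text{and}\quad
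|w-a_\b|\asymp\vr(w)\text{ on $W_\b$ if $\b$ is a root level}.
\end{equation}
The tower is the locally compact disjoint union
$$
Y=\{(z,\a):z\in J\cap W_\a\}.
$$
On level $\a$ we use the distance $d$ of the cylinder
$(\C\sms\{a_\a\},|dz|/|z-a_\a|)$. For $x=(z,\a)$, we denote by
$B(x,r)\subset\C$ the ball about $z$ for this distance.

Let $\eta_*$ be equal to $1$ on $[0,1/3]$, to $0$ on $[2/3,\infty)$, and
affine in between. Put $\eta_a(w)=\eta_*(|w-a|/\d\vr_a)$ and
$\eta_o=1-\sum_{v\in S}\eta_v$. Then $|\nabla\eta_\b|\preceq1/\vr$,
uniformly in $\b$. Let $q_a=\eta_{f(a)}\circ f$ on $U_a$ and $q_a=0$
elsewhere. If $\a=o$ or $\a$ is a pole, let $q_\a=0$. For $f(z)\in X$
define
$$
p_{\a\b}(z)=q_\a(z)\,\1_{\{\b=f(\a)\}}
+(1-q_\a(z))\,\eta_\b(f(z))\,\1_{\{\b\text{ root}\}} .
$$
Then $\sum_\b p_{\a\b}(z)=1$.

Let $x=(z,\a)\in Y$, $w=f(z)\in X$ and $p_{\a\b}(z)>0$. Then $y=(w,\b)$
belongs to $Y$. We call $x\to y$ a \emph{transition} and put
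$$
p(x,y)=p_{\a\b}(z),\qquad
\De(x,y)=\frac{|f'(z)|\,|z-a_\a|}{|w-a_\b|}.
$$
The transition is \emph{central} if $\b=f(\a)$ and $q_\a(z)>0$.
Otherwise it is \emph{falling}. In that case $\b$ is a root level,
$q_\a(z)<1$ and $p(x,y)\le\eta_\b(w)$. A \emph{path} is a finite
sequence of consecutive transitions. Its derivative $\De$ is the product
of the derivatives of these transitions.

\begin{lem}\label{geom}
{\rm(a)} Falling transitions satisfy $\De\asymp1+|z-a_\a|/s(z)$. In
particular, $\De\succeq1$ for all transitions.

{\rm(b)} There is $0<\d_1<\e/4$ such that
$B(y,\d_1)\subset D(w,\vr(w)/2)$ for all $y=(w,\b)\in Y$, and such that
the following holds for every transition $x\to y$. The branch $g$ of
$f^{-1}$ with $g(w)=z$ omits $a_\a$ on $B(y,\d_1)$. Along this branch,
$p_{\a\b}$ and $\log\De$ are uniformly Lipschitz on $B(y,\d_1)$, and
$\log\De$ oscillates by at most $\e$. For $r\le\d_1$,
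\begin{equation}\label{balls}
B(x,e^{-\e}r/\De)\subset g(B(y,r))\subset B(x,e^{\e}r/\De).
\end{equation}
\end{lem}

\begin{proof}
(a) By \eqref{compare} it suffices to show $|z-a_\a|\succeq s(z)$. For
$\a=o$ this follows from \eqref{inj}, since $f$ is injective on
$D(z,s(z)/4)$. Let $\a=a\in\cP$ and suppose that $|z-a|<\d s(z)/40$. By
Koebe's $\frac14$-theorem, $a\in g(D(w,\d\vr(w)/10))$. Then $f(a)\in X$,
$|w-f(a)|<\d\vr_{f(a)}/5$ and $z\in U_a$. So $q_a(z)=1$, a
contradiction. For central transitions, $\De\succeq1$ by
\eqref{central}.

(b) By \eqref{compare}, $g$ is univalent on a ball of fixed radius about
$y$. Since $\De\succeq1$, it maps a smaller ball of fixed radius into
$D(z,|z-a_\a|/2)$. So
$\xi\mapsto\log\big(g(a_\b+(w-a_\b)e^\xi)-a_\a\big)$ is univalent on a
fixed disc about $0$, and its derivative has modulus $1/\De$. Koebe's
theorem gives the claims on $\De$ and \eqref{balls}. The intersection of
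two discs is connected, so on $D(w,\vr(w))$ the function $q_\a\circ g$
is either $0$ or $\eta_{f(\a)}$. This gives the claim on $p_{\a\b}$.
\end{proof}

\subsection{The transfer operator of the tower}
For functions $\Phi$ on $Y$ put
$$
\cT_t\Phi(y)=\sum_{x\to y}p(x,y)\De(x,y)^{-t}\Phi(x),\qquad
\cM_t\Phi(y)=\sum_{x\to y}\De(x,y)^{-t}\Phi(x).
$$
We give the levels the weights
$$
\om_a=\sum_{v\in S,\ n\ge0:\ f^n(v)=a}e^{-\e n},\qquad
\om_o=\sum_{a\in\cP}\om_a<\infty,
$$
and write $\om(z,\a)=\om_\a$. Then $\om\le\om_o$ everywhere, $\om\ge1$
on root levels, and
\begin{equation}\label{omega}
\sum_{a\in\cP:\,f(a)=a'}\om_a\le e^\e\om_{a'}\qquad(a'\in\cP).
\end{equation}

\begin{prop}\label{drift}
Let $u>\Th$ and $y=(w,\b)$. The central transitions contribute at most
$e^{(u+1)\e}\om(y)$ to $\cM_u\om(y)$. The contribution $F_u(y)$ of the
falling ones is bounded, tends to $0$ as $w\to S$, and satisfies
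$$
\limsup_{w\to\infty}F_u(w,o)\le\sum_{a\in\cP,\ f(a)=\infty}\om_a .
$$
Consequently $\cM_u\om\preceq\om$, and $\cM_u\om\le e^{(u+2)\e}\om$
outside a compact subset $K_u$ of the root levels.
\end{prop}

\begin{proof}
At most $d_a$ central transitions lead from level $a$ to $y$. Since
$u>1$, the first claim follows from \eqref{central} and \eqref{omega}.

By Lemma~\ref{geom}(a) and Proposition~\ref{uniform}(a), the falling
transitions from level $\a$ contribute at most $C\om_\a$, which is
summable in $\a$. By dominated convergence we may therefore fix $\a$. If
$\a$ is not a pole, these transitions start at a definite distance from
$a_\a$, and Proposition~\ref{uniform}(b) applies. If $\a=a$ is a pole of
order $d$, there are in addition $d$ preimages near $a$ when
$w\to\infty$. For them $\De\to d$, so in the limit they contribute
$d^{1-u}\om_a\le\om_a$.

Finally, no central transition ends on level $o$, and $F_u(w,\b)=0$
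unless $\b$ is a root level and $\eta_\b(w)>0$. So we can take for $K_u$
the set of $(w,\b)\in Y$ with $\b$ a root level,
$w\in\operatorname{supp}\eta_\b$ and $1/R\le\vr(w)\le R$, for large $R$.
\end{proof}

Let $\ell(z,\a)=|z-a_\a|/(1+|z|^2)$, a bounded function on $Y$. We pass
between $J$ and $Y$ by means of
$$
\iota_t\phi(z,\a)=\1_{\{\a\text{ root}\}}\,\eta_\a(z)\ell(z,\a)^t\phi(z),
\qquad
\pi_t\Phi(z)=\sum_{\a:\,z\in W_\a}\ell(z,\a)^{-t}\Phi(z,\a).
$$
We have $\ell(y)\De(x,y)=\ell(x)|f'(z)|_\sg$ and $\sum_\b p_{\a\b}=1$.
Hence, on $J\cap X$,
\begin{equation}\label{conj}
\pi_t\iota_t\phi=\phi\quad\text{and}\quad\pi_t\cT_t\Phi=\cL_t\pi_t\Phi .
\end{equation}
Thus $\cL_t^n\phi=\pi_t\cT_t^n\iota_t\phi$ on $J\sms\cP$. By the
definition of $\om$, we have $\pi_t\om(w)<\infty$ at every good point
$w\in J$. Since $\iota_t\1\preceq\om$ and $\cT_t\om\preceq\om$, it
follows that $\P(t)<\infty$ for $t>\Th$. In particular $\P$ is
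continuous on $(\Th,\infty)$, and $I(f)$ is open.

\section{Expansion along paths}

\begin{lem}\label{nocontr}
Every path of length $n$ has $\De\succeq e^{-3\e n}$.
\end{lem}

\begin{proof}
Fix $u>\Th$ and $K=K_u$. For a path from $x$ to $y$ put
$\tilde\De=\De\,(\om(y)/\om(x))^{1/u}$. By Proposition~\ref{drift},
every transition has $\tilde\De\ge c_1$ for some $c_1\in(0,1)$, and a
transition that ends outside $K$ has $\tilde\De\ge e^{-3\e}$. Let
$M=\om_o/c_1$.

\smallskip\noindent\emph{Claim:} there is $N$ such that every path of
length $N$ starting in $K$ has an initial piece, of some length
$k\ge1$, with $\De\ge Me^{-\e k}$.

\smallskip
If a path starting at $x$ has no such piece, then $f^N$ is holomorphic
and injective on $B(x,\d_1/M)$ by \eqref{balls}. Suppose that this
happens for all $N$. Since $K$ is compact, all iterates of $f$ are then
holomorphic and injective on a disc that meets $J$. This contradicts the
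blow-up property, applied to two disjoint subdiscs that meet $J$. The
claim follows.

\smallskip
After $k$ steps from a root level we have $\om\ge e^{-\e k}$. So the
piece given by the claim has $\tilde\De\ge c_1^{-1}e^{-2\e k}$. Cut a
path alternately into a (possibly empty) piece that runs up to the next
visit to $K$, and a piece given by the claim. A piece of the first kind,
of length $k$, has $\tilde\De\ge c_1e^{-3\e k}$. The process stops with
fewer than $N$ steps left. Hence $\tilde\De\ge c_1^{N+1}e^{-3\e n}$.

This proves the lemma for paths that start on a root level, because
$\De\ge\tilde\De/\om_o$ for them. Any other path consists of central
transitions, each with $\De\ge e^{-\e}$, possibly followed by one
falling transition and a path that starts on a root level.
\end{proof}

By this lemma and \eqref{balls}, the branch of $f^{-n}$ along a path of
length $n$ ending at $y=(w,\b)$ is univalent on $B(y,ce^{-4\e n})$. So
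Lemma~\ref{chain} applies to these branches with $\theta=4\e$, uniformly
for $y$ in a compact set. It also applies, uniformly in $\b$, when $w$
is a fixed good point.

For paths from $K_u$ to $K_u$ we have $1/\De\asymp g^\#(w)$. For a given
starting point, the products of the probabilities $p$ along the paths of
length $n$ add up to at most $1$. Therefore
\begin{equation}\label{loops}
\sup_{K_u}\cT_u^n\1_{K_u}\preceq e^{n(\P(u)+2uA\sqrt\e)}.
\end{equation}
The same holds for any other compact subset of $Y$.

We now turn expansion into a weight function. On root levels we write
$\eta(w,\b)=\eta_\b(w)$.

\begin{prop}\label{weight}
For $b>0$ there is $V:Y\to(0,\infty)$ with the following properties.
\begin{itemize}
\item[(V1)] $V$ and $1/V$ are bounded on compact sets, $V\succeq\ell^b$
on root levels, and $V/\om$ is bounded on the fibre over each good
point.
\item[(V2)] For $u>\Th+b$ we have $\cM_uV\preceq V$ and
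$$
\cT_uV\le\ka_uV+C\eta\1_{K},\qquad \log\ka_u=-b\chi+O(\sqrt\e),
$$
where $K$ is a compact subset of the root levels that depends on $u$.
The error term is locally uniform in $u$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\chi'=\chi-4A\sqrt\e$ and put
$$
\Gamma(w,\b)=|w-a_\b|\,\sup e^{n\chi'}g^\#(w),\qquad V=\om\,\Gamma^b .
$$
The supremum is over all paths of length $n\ge0$ that end at $(w,\b)$,
and $g$ is the inverse branch along the path. The case $n=0$ gives
$\Gamma\ge\ell$. The upper bounds in (V1) follow from Lemma~\ref{chain}
and \eqref{compare}. By prolonging paths we see that
\begin{equation}\label{gamma}
\Gamma(x)\le e^{-\chi'}\De(x,y)\Gamma(y)\quad
\text{for every transition }x\to y .
\end{equation}
So $\De^{-u}V(x)\le e^{-b\chi'}\Gamma(y)^b\De^{-(u-b)}\om(x)$. Now (V2)
follows from Proposition~\ref{drift} with exponent $u-b$, since
$p\le\eta$ for falling transitions.
\end{proof}

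In Sections~\ref{gap}--\ref{equil} we use $V$ only through (V1) and
(V2).

\section{The spectral gap and real analyticity}\label{gap}

Fix $t_0\in I(f)$. Then $\P(t_0+1)<\P(t_0)$. For $\chi>0$ this follows
from \eqref{slope}. For $\chi=0$ it follows from convexity, because
$\P(t_0)>0\ge\P(2)$. So we can choose $b,\ka,\vartheta$ with
\begin{equation}\label{choice}
0<b<t_0-\Th,\qquad
\max\{e^{-b\chi},e^{\P(t_0+1)}\}<\ka<\vartheta<e^{\P(t_0)}.
\end{equation}
Next we take an open interval $I_0\ni t_0$ and $\e$ so small that, for
all $t\in I_0$,
$$
t>\Th+b,\qquad e^{(t+1)\e}\ka<\vartheta<e^{\P(t)},\qquad
\max\{\ka_t,\ka_{t+1},e^{\P(t+1)+2(t+1)A\sqrt\e}\}<\ka .
$$
This fixes the tower and $V$. Let $t\in I_0$, and write
$|\Phi|_V=\sup|\Phi|/V$.

\begin{lem}\label{next}
$\cT_{t+1}^nV\preceq\ka^nV$.
\end{lem}

\begin{proof}
Let $K$ be given by (V2) for $u=t+1$. Iteration gives
$$
\cT_{t+1}^nV\le\ka_{t+1}^nV+C\sum_{j<n}\ka_{t+1}^{n-1-j}\cT_{t+1}^j\1_K .
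$$
On $K$ this is $O(\ka^n)$ by \eqref{loops}. Outside $K$ we have
$\cT_{t+1}^nV\le\ka|\cT_{t+1}^{n-1}V|_VV$. The lemma follows by
induction.
\end{proof}

From now on $K$ is the set given by (V2) for $u=t$.

\subsection{Quasi-compactness}
The function $V$ need not be continuous, so we use pointwise gradients
in the sense of Haj\l asz \cite{Ha}. Extend every function on $Y$ by
zero to all pairs $(z,\a)$ with $z\in J\sms\{a_\a\}$. Call
$G:Y\to[0,\infty)$ a \emph{gradient} of $\Phi:Y\to\C$ if
$$
|\Phi(y)-\Phi(y')|\le d(y,y')\big(G(y)+G(y')\big)
$$
for all such pairs $y,y'$ on a common level. Let $\cB$ be the Banach
space with the norm $\|\Phi\|=|\Phi|_V+\inf_G|G|_V$.

The following facts are immediate from (V1) and \eqref{compare}. The
unit ball of $\cB$ is uniformly Lipschitz on each compact subset of $Y$.
The space $\cB$ contains the compactly supported Lipschitz functions. It
is stable under $\Phi\mapsto|\Phi|$ and, for real $\Phi$, under
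$\Phi\mapsto\min\{\Phi,1\}$. A Lipschitz function on $J$, viewed as a
function on $Y$, is a bounded multiplier of $\cB$. We have
$\iota_t\1\in\cB$, because $\eta$ and $\log\ell$ are Lipschitz on root
levels and $\ell^t\preceq V$ there. Finally,
$\Phi\mapsto\pi_t\Phi(w)$ is a bounded functional for each good
$w\in J$.

\begin{lem}\label{LY}
Let $u\in\C$ and $\tau=\Re u>\Th+b$. If $G$ is a gradient of
$\Phi\in\cB$ with $|G|_V<\infty$, then
$$
e^{(\tau+1)\e}\cT_{\tau+1}G+C\cM_\tau|\Phi|
$$
is a gradient of $\cT_u\Phi$, with $C$ locally bounded in $u$. The
operators $\cT_u$ are bounded on $\cB$ and depend holomorphically on
$u$.
\end{lem}

\begin{proof}
Let $y=(w,\b)$, $y'=(w',\b)$ and $d=d(y,y')$. We may assume that one of
the two points is in $Y$. If $d\ge\d_1$, it suffices to take
$C\ge1/\d_1$. Otherwise we pair the terms of the two sums by means of
the branches $g$ of $f^{-1}$. Let $x=(g(w),\a)$ and $x'=(g(w'),\a)$, and
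let $p,p',\De,\De'$ be the corresponding values of $p_{\a\b}$ and $\De$.
Only those pairs matter for which $x\to y$ or $x'\to y'$ is a
transition, and Lemma~\ref{geom}(b) applies to them. Say $p'\le p$. The
two terms differ by at most
$$
|p\De^{-u}-p'\De'^{-u}|\,|\Phi(x)|
+p'\De'^{-\tau}d(x,x')\big(G(x)+G(x')\big).
$$
The first summand vanishes unless $x\to y$ is a transition, and it is at
most $Cd\,\De^{-\tau}|\Phi(x)|$. The second one is at most
$$
e^{(\tau+1)\e}d\,\big(p\De^{-\tau-1}G(x)+p'\De'^{-\tau-1}G(x')\big).
$$
Summation proves the first assertion. By (V2) and $\De\succeq1$, the
norms $\|\cT_u\|$ are locally bounded. Since each function
$u\mapsto\cT_u\Phi(y)$ is holomorphic, Cauchy's formula shows that
$u\mapsto\cT_u$ is holomorphic in norm.
\end{proof}

Write $\cT=\cT_t$, and let $\Lambda$ be its spectral radius on $\cB$.

\begin{lem}\label{qc}
The essential spectral radius of $\cT$ is at most $\vartheta$, and
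$\Lambda\ge e^{\P(t)}>\vartheta$.
\end{lem}

\begin{proof}
Put $N_n(\Phi)=\max_{j\le n}\sup_K|\cT^j\Phi|$. Since $\cT V\le\ka V$
outside $K$, we have
\begin{equation}\label{sup}
|\cT^n\Phi|_V\le\ka^n|\Phi|_V+C_nN_n(\Phi).
\end{equation}
Let $\cT'=e^{(t+1)\e}\cT_{t+1}$. By Lemma~\ref{LY}, a gradient of
$\cT^n\Phi$ is
$$
(\cT')^nG+C\sum_{k<n}(\cT')^{n-1-k}\cM_t|\cT^k\Phi| .
$$
Together with Lemma~\ref{next} and \eqref{sup}, this gives
$$
\|\cT^n\Phi\|\le C\vartheta^n\|\Phi\|+C_nN_n(\Phi).
$$
By the Arzel\`a--Ascoli theorem, the unit ball of $\cB$ is totally
bounded for the seminorm $N_n$. So its image under $\cT^n$ is covered by
finitely many sets of diameter $3C\vartheta^n$. Nussbaum's formula for
the essential spectral radius gives the first claim, as in \cite{He}.
The second one follows from
$\cL_t^n\1(w)=\pi_t\cT^n\iota_t\1(w)$ at a good point $w\in J$.
\end{proof}

\subsection{The leading eigenvalue}
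Let $y_*=(z_*,o)$.

\begin{lem}\label{irred}
Let $\Phi\in\cB$ be non-negative and not identically zero.
\begin{itemize}
\item[(a)] $\cT^n\Phi(y_*)>0$ for all large $n$.
\item[(b)] Every $w\in J\cap X$ has a preimage $z$ such that
$\cT^n\Phi(z,o)>0$ for some $n$.
\item[(c)] There are $C,N$ such that
$\cT V\le\ka V+C\sum_{n\le N}\cT^n\Phi$.
\end{itemize}
\end{lem}

\begin{proof}
We have $\eta_o=1$ on $\{\vr\ge r_1\}$. So every piece of orbit in
$J\cap\{\vr\ge r_1\}$, and in particular the cycle of $z_*$, is a path
on level $o$.

(a) By the blow-up property, for all large $n$ there is $(z,\a)$ with
$\Phi(z,\a)>0$ and $f^n(z)=z_*$. The orbit of $z$ lies in $X$, so it
lifts to an infinite sequence of transitions starting at $(z,\a)$. From
time $n$ on, no level in $S$ can occur, because $\d r_0<r_1$. If level
$o$ did not occur either, all further transitions would be central. The
centres would then form an orbit $(a_k)$ with
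$0<|a_k-f^k(z_*)|\le2\d\vr(f^k(z_*))$, contrary to the choice of $\d$.
So the lift reaches level $o$, and it stays there. Hence
$\cT^j\Phi(y_*)>0$ for all large $j$ congruent to $n$ modulo the period
of $z_*$. Apply this to one $n$ in each residue class.

(b) By (a), some $\cT^j\Phi$ is positive near $y_*$. Take $z=w_{-1}$
from Lemma~\ref{back}.

(c) Let $(w,\b)\in K$ and take $z,n$ from (b). Since
$p_{o\b}=\eta_\b\circ f$, we have $\cT^{n+1}\Phi\succeq\eta$ near
$(w,\b)$. Now use the compactness of $K$ and (V2).
\end{proof}

\begin{prop}\label{spectral}
We have $\Lambda=e^{\P(t)}$. This is an algebraically simple eigenvalue
of $\cT$, and the rest of the spectrum lies in a smaller disc. Thus, for
some $0<\vartheta_1<1$,
\begin{equation}\label{conv}
\|\Lambda^{-n}\cT^n\Phi-\hat m(\Phi)\hat\psi\|\preceq\vartheta_1^n\|\Phi\| .
\end{equation}
Here $\hat\psi\ge0$, the function $\pi_t\hat\psi$ is positive on
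$J\cap X$, the functional $\hat m$ is strictly positive, and
$|\hat m(\Phi)|\preceq|\Phi|_V$.
\end{prop}

\begin{proof}
If an operator preserves a closed generating cone and its spectral
radius exceeds its essential spectral radius, then the spectral radius
has an eigenvector in the cone \cite{Nu}. So there is a non-zero
$\hat\psi\ge0$ with $\cT\hat\psi=\Lambda\hat\psi$. By
Lemma~\ref{irred}(a), every such eigenfunction is positive at $y_*$. By
Lemma~\ref{irred}(b) and \eqref{conj}, $\pi_t\hat\psi>0$ on $J\cap X$.

Lemma~\ref{irred}(c) gives $\cT V\le\ka V+C\hat\psi$, whence
$\cT^nV\preceq\Lambda^nV$. So the eigenvalues of modulus $\Lambda$ have
no Jordan blocks. The Ces\`aro means of $\Lambda^{-n}\cT^n$ therefore
converge to a positive projection $\Pi$ onto $\ker(\cT-\Lambda)$. Put
$\hat m(\Phi)=\Pi\Phi(y_*)/\hat\psi(y_*)$. Then
$\hat m\circ\cT=\Lambda\hat m$, $\hat m(\hat\psi)=1$ and
$|\hat m(\Phi)|\preceq|\Phi|_V$. If $\Phi\ge0$ is non-zero, then
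Lemma~\ref{irred}(c) gives
$$
\Lambda^n\hat\psi\preceq\cT^nV\le\ka^nV
+C\sum_{j<n}\ka^{n-1-j}\sum_{i\le N}\cT^{i+j}\Phi .
$$
Divide by $\Lambda^n$, evaluate at $y_*$ and average over $n$. This
yields $\hat m(\Phi)>0$.

Now let $\cT\Phi=\zeta\Lambda\Phi$ with $|\zeta|=1$ and $\Phi\ne0$. The
function $\cT|\Phi|-\Lambda|\Phi|$ is non-negative and is annihilated by
$\hat m$, so it vanishes. Hence $\Phi(y_*)\ne0$. Thus evaluation at
$y_*$ is injective on the eigenspace, which is therefore
one-dimensional. Moreover $|\cT^n\Phi(y_*)|=\cT^n|\Phi|(y_*)$. So at the
starting point of any path of length $n$ to $y_*$, the function $\Phi$
either vanishes or has the argument of $\zeta^n\Phi(y_*)$. By
Lemma~\ref{irred}(a), paths of two consecutive lengths lead to $y_*$
from any neighbourhood of $y_*$. By continuity, $\zeta=1$. This proves
\eqref{conv}.

Finally, \eqref{conv} and \eqref{conj} show that
$\Lambda^{-n}\cL_t^n\1(w)$ has a positive finite limit at every good
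$w\in J$. So $\Lambda=e^{\P(t)}$.
\end{proof}

For $t\in I_0$ the number $e^{\P(t)}$ is thus the simple, strictly
dominant eigenvalue of the holomorphic family $\cT_t$. By perturbation
theory \cite{Ka}, $\P$ is real-analytic near $t_0$, and hence on $I(f)$.

\section{Conformal measures and Gibbs states}\label{gibbs}

Here we prove parts (1)--(3) of Theorem~\ref{main}. We drop the index
$t$, and we scale $\hat\psi$ and $\hat m$ so that
$\hat m(\iota\1)=\hat m(\hat\psi)=1$.

\begin{lem}\label{measure}
The functional $\hat m$ is given by a Radon measure on $Y$. There is a
probability measure $m$ on $J\cap X$, with support $J$, such that for
all Borel functions $\Phi\ge0$
$$
\int\Phi\,d\hat m=\int\pi\Phi\,dm\quad\text{and}\quad
\int\cT\Phi\,d\hat m=\Lambda\int\Phi\,d\hat m .
$$
\end{lem}

\begin{proof}
Let $\Phi_j\in\cB$ decrease pointwise to $0$. By Dini's theorem,
$N_n(\Phi_j)\to0$ for each $n$. So \eqref{sup} gives
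$$
\lim_j\hat m(\Phi_j)=\Lambda^{-n}\lim_j\hat m(\cT^n\Phi_j)
\preceq(\ka/\Lambda)^n ,
$$
and the limit is $0$. By the Daniell--Stone theorem, $\hat m$ is a
measure. Define $m$ by $\int\phi\,dm=\int\iota\phi\,d\hat m$. It has
full support because $\hat m$ is strictly positive.

It suffices to check the two identities for compactly supported
Lipschitz functions $\Phi$, and for these the second one is known. The
function $\Phi'=\Phi-\iota\pi\Phi$ belongs to $\cB$ and $\pi\Phi'=0$. By
\eqref{conj}, $\pi\cT^n\Phi'(w)=0$ at good points $w$. So
$\hat m(\Phi')=0$ by \eqref{conv}, which is the first identity.
\end{proof}

Put $\psi=\pi\hat\psi$ and $\mu=\psi m$. Part (2) follows from
\eqref{conv} and \eqref{conj}.

The measure $\mu$ is the projection of $\hat\psi\hat m$ to $J$. For
bounded Borel functions $\phi_1,\phi_2$ we therefore have
$$
\int\phi_1\cdot\phi_2\circ f^n\,d\mu
=\int\phi_2\,\Lambda^{-n}\cT^n(\phi_1\hat\psi)\,d\hat m .
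$$
So $\mu$ is invariant and, by \eqref{conv},
$$
\Big|\int\phi_1\cdot\phi_2\circ f^n\,d\mu
-\int\phi_1\,d\mu\int\phi_2\,d\mu\Big|
\preceq\vartheta_1^n\|\phi_1\|_{\rm Lip}\|\phi_2\|_\infty .
$$
By approximation, exponential decay also holds for H\"older $\phi_1$.
Let $\mathcal U$ be the adjoint of $\phi\mapsto\phi\circ f$ in
$L^2(\mu)$. For a H\"older function $\phi$ of mean zero, the functions
$\mathcal U^n\phi$ are uniformly bounded and exponentially small in
$L^1(\mu)$. Hence $\sum_n\|\mathcal U^n\phi\|_2<\infty$, which is
Gordin's condition \cite{Go} for the Central Limit Theorem. This proves
(3).

The measure $\mu$ is ergodic and has infinite support, so it has no
atoms. It is equivalent to $m$, so it is the only invariant probability
measure absolutely continuous with respect to $m$. Lemma~\ref{measure}
and \eqref{conj} now give $\int\cL\phi\,dm=\Lambda\int\phi\,dm$ for all
Borel $\phi\ge0$. This means that $m$ is conformal.

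Let $m'$ be another atomless conformal probability measure. For a
Lipschitz function $\phi\ge0$, Fatou's lemma and \eqref{conv} give
$$
\int\phi\,dm'=\int\pi(\Lambda^{-n}\cT^n\iota\phi)\,dm'\quad
\text{for all $n$, and so}\quad
\int\phi\,dm'\ge c\int\phi\,dm,
$$
where $c=\int\psi\,dm'\le1$. The non-negative measure $m'-cm$ gives
integral zero to the positive function $\psi$. So $m'=cm$, and $m'=m$.

For the rest of (1), put
$$
k(z)=\frac{\psi(z)}{\Lambda|f'(z)|_\sg^t\,\psi(f(z))}.
$$
If $w\in J\sms\cP$ and $\psi(w)<\infty$, then $0<k<1$ on $f^{-1}(w)$ and
$\sum_{f(z)=w}k(z)=1$. Let $\nu$ be an ergodic invariant probability
measure carried by such points. Birkhoff's theorem for $-\log k\ge0$
shows that $\frac1n\log|(f^n)'|_\sg$ converges in measure to the number
$\chi(\nu)$ defined by
\begin{equation}\label{exponent}
\P(t)+t\chi(\nu)=-\int\log k\,d\nu\in(0,\infty].
\end{equation}
This applies to $\nu=\mu$.

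\begin{lem}\label{dimension}
We have $\chi(\mu)=-\P'(t)>0$ and $\mu(J_r(f))=1$. The local dimension
of $m$ is almost everywhere equal to $t-\P(t)/\P'(t)$, which is
positive.
\end{lem}

\begin{proof}
Consider the stationary Markov chain $x_n=(z_n,\a_n)$, $n\in\mathbb Z$,
with marginal $\hat\psi\hat m$, in which $x_{n-1}=x$, given $x_n=y$, has
probability $p(x,y)\De(x,y)^{-t}\hat\psi(x)/(\Lambda\hat\psi(y))$. Let
$\De_n$ denote the derivative either of $x_{-n}\to\dots\to x_0$ or of
$x_0\to\dots\to x_n$. For small real $u$, Proposition~\ref{spectral}
gives
$$
\mathbb E\,\De_n^{-u}=\Lambda^{-n}\hat m(\cT_{t+u}^n\hat\psi)
\preceq e^{n(\P(t+u)-\P(t))}.
$$
By Chebyshev's inequality and the Borel--Cantelli lemma,
$\frac1n\log\De_n\to-\P'(t)$ almost surely. Since $\log\De$ and
$\log|f'|_\sg$ differ by a coboundary, $\chi(\mu)=-\P'(t)$. By
convexity,
$$
\chi(\mu)\ge\P(t)-\P(t+1)>\log(\vartheta/\ka)>\e .
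$$
So, by \eqref{balls}, almost surely all inverse branches along the past
are univalent on a common disc about $z_0$.

By Birkhoff's theorem, for almost every trajectory there are $r>0$ and
times $n_j\to\infty$ with $n_{j+1}/n_j\to1$ such that the points
$x_{n_j}$ stay in a compact set and $D(z_{n_j},2r)$ pulls back
univalently to $z_0$. Thus $z_0\in J_r(f)$. By Koebe's theorem and
conformality, the pullback of $D(z_{n_j},r)$ lies between two discs
about $z_0$ with radii $\asymp1/\De_{n_j}$, and its $m$-measure is
$\asymp\Lambda^{-n_j}\De_{n_j}^{-t}$. So the local dimension of $m$ at
$z_0$ is $t+\P(t)/\chi(\mu)$. It is positive by \eqref{exponent}.
\end{proof}

\section{The variational principle}\label{equil}

We now prove part (4). Let $\nu$ be ergodic and of positive dimension.
By ergodicity it vanishes on all sets of dimension zero. So it has no
atoms, it is carried by good points, and \eqref{exponent} applies.
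Assume $0<\chi(\nu)<\infty$. We work in the natural extension, whose
points are the orbits $(z_n)_{n\in\mathbb Z}$. Let $\cF_n$ be the
$\sg$-algebra generated by $z_n$.

\begin{lem}\label{rokhlin}
$\mathrm h_\nu(f)=H(\cF_0\,|\,\cF_1)$.
\end{lem}

\begin{proof}
The inequality $\ge$ holds for every endomorphism. For the converse, put
$\gamma(z)=\sum_{a\in\cP}\om_a/|z-a|$. This function is finite at good
points, and $\gamma\ge1/\vr$. Let $w=f(z)$. For each $a$, either
$|z-a|\ge s(z)/8$, or Koebe's theorem gives
$|z-a||f'(z)|\succeq|w-f(a)|$. Hence, by \eqref{omega}, the function
$\log\big(|f'(z)|\gamma(w)/\gamma(z)\big)$ is bounded below. It is
cohomologous to $\log|f'|_\sg$, so it is integrable, with integral
$\chi(\nu)$. Consequently the numbers
$$
\theta_n=\big(|(f^n)'(z_{-n})|\,\vr(z_{-n})\big)^{-1}
$$
almost surely decay exponentially.

If the branch of $f^{-n}$ along the orbit has distortion at most $2$ on
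$D(z_0,r)$, then its image lies in $D(z_{-n},2r\theta_n\vr(z_{-n}))$. On
this disc the next branch has distortion $1+O(r\theta_n)$. By induction,
all these branches are univalent on a common disc about $z_0$.

Choose a disc $D$ and a set $\Omega$ of orbits, of positive measure, on
which the following holds: $z_0\in D$, $\gamma(z_0)$ is bounded,
$\theta_n\to0$ uniformly, and all backward branches are univalent on
$2D$. For an orbit in $\Omega$, let $N$ be the time since its previous
visit to $\Omega$, and let $g$ be the branch of $f^{-N}$ on $2D$ with
$g(z_0)=z_{-N}$. Shrinking $\Omega$, we may assume that $N$ is always so
large that $|g'|\le1/2$ on $D$. Let $\xi$ be the partition into the
complement of $\Omega$ and the sets on which $(N,g)$ is constant.

By Kac's formula, $N$ and $\log|g'(z_0)|$ are integrable on $\Omega$.
For given $N$ the sets $g(D)\subset2D$ are disjoint, so there are
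$O(e^{2j})$ branches with $\sup_D|g'|\ge e^{-j}$. Hence $\xi$ has finite
entropy. Since the branches contract, the $\xi$-itinerary at the times
$n\ge0$ determines $z_0$. So, for every partition $\zeta$ of finite
entropy that refines $\xi$,
$$
n\,\mathrm h(\zeta)=H(\zeta_0^{n-1}|\zeta_n^\infty)
\le H(\zeta_0^{n-1}|\cF_n)
\le nH(\cF_0|\cF_1)+\sum_{j<n}H(\zeta|\cF_{-j}).
$$
The last sum is $o(n)$, because the $\cF_{-j}$ increase to the full
$\sg$-algebra.
\end{proof}

We conclude by the classical argument for $g$-measures \cite{Le}. By
Lemma~\ref{rokhlin}, Jensen's inequality and \eqref{exponent},
$$
\mathrm h_\nu(f)\le-\int\log k\,d\nu=\P(t)+t\chi(\nu).
$$
Equality holds exactly when the conditional law of $z_0$ given $z_1$ is
$k$. This is the case for $\mu$, to which the above applies by
Lemma~\ref{dimension}. Conversely, if it is the case for $\nu$, then for
every Lipschitz function $\phi$
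$$
\int\phi\,d\nu
=\int\frac{\pi\big(\Lambda^{-n}\cT^n(\phi\hat\psi)\big)}{\psi}\,d\nu
\longrightarrow\int\phi\,d\mu
$$
by \eqref{conv} and bounded convergence. So $\nu=\mu$. The proof of
Theorem~\ref{main} is complete.

\section{Phase transitions}

\subsection{Proof of Theorem~\ref{dichotomy}}
By continuity, $\P(h)=0$. If $\chi>0$, then $h\in I(f)$ and
Theorem~\ref{main} applies. If $\chi=0$, then $\P=0$ on $[h,\infty)$ by
\eqref{slope}, while $\P$ is positive and analytic on $(\Th,h)$. \qed

\subsection{Two examples}
For $f=2\pi ie^z$, the singular value is mapped to the repelling fixed
point $2\pi i$. A good point $w$ near $2\pi i$ has a preimage $z$ of
order $n$ with $|z|\asymp|(f^n)'(z)|^{-1}\asymp(2\pi)^{-n}$. The point
$z$ has a preimage $z'$ with $|z'|\preceq n$, and $|f'(z')|=|z|$. So
$\cL_t^{n+1}\1(w)\succeq n^{-2t}$. Hence $\P\ge0$ and $\chi=0$.

For $f=e^z$ we follow an idea of Misiurewicz \cite{Mi}. A cycle
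$z_k=x_k+iy_k$ of period $n$ contains no real point, and
$y_{k+1}=e^{x_k}\sin y_k$. So its multiplier has modulus $\prod_ku_k$,
where $u_k=|y_k/\sin y_k|\ge1$. If $|y_k|\le\pi/4$, then
$x_{k+1}\ge\max\{0,x_k+1/2\}$. So some indices $j$ have $|y_j|>\pi/4$.
Suppose that such a $j$ is immediately preceded by exactly $l$ indices
with $|y_k|\le\pi/4$. Then $u_j\ge1.1$ and, if $l\ge1$,
$$
u_ju_{j+1}\ge u_j|y_{j+1}|=|y_j|e^{x_j}\ge\tfrac\pi4e^{(l-1)/2}.
$$
So $u_ju_{j+1}\ge e^{c(l+1)}$ with an absolute constant $c>0$. The
product over these $j$ gives $(\prod_ku_k)^2\ge e^{cn}$. Hence $\chi>0$.

\subsection{Proof of Theorem~\ref{expo}}
Let $f=\lambda e^z$, so that $S=\{0\}$ and $\Th=1$. If $T$ is not empty,
it is the zero set of the non-negative convex function
$\P(t)-(t-1)\min_{u>1}\P(u)/(u-1)$. This proves the assertion on $T$.

Let $t_0\in(1,\infty)\sms T$. There is $u_0>1$ such that
$$
\P(t_0)>-(t_0-1)\chi_*,\qquad\text{where }\chi_*=-\P(u_0)/(u_0-1).
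$$
By Theorem~\ref{main} we may assume $\P(t_0)\le0$. Then $\P(u_0)<0$, so
$\chi>0$ and $\P(t_0+1)<\P(t_0)$ by \eqref{slope}. Thus \eqref{choice}
can be arranged with $\chi_*$ in place of $\chi$.
Sections~\ref{gap}--\ref{equil} then apply without change, once we have
the following lemma.

\begin{lem}
For $f=\lambda e^z$, Proposition~\ref{weight} holds with $\chi_*$ in
place of $\chi$.
\end{lem}

\begin{proof}
Central transitions now have $\De\le e^\e$, and falling ones have
$\De=|z-a_\a|$. We use periodicity to produce many inverse branches from
a single path.

Consider a path $x_0\to\dots\to x_n$, $x_j=(z_j,\a_j)$, with derivative
$\De$ and with $F$ falling transitions. Let $\De_j=\De(x_j,x_{j+1})$ and
put
$$
\rho_0=\d_1,\qquad\rho_{j+1}=\min\{\d_1,e^{-\e}\De_j\rho_j\},\qquad
N_j=e^{-\e}\De_j\rho_j/\rho_{j+1}\ge1 .
$$
Then $N_j=1$ for central transitions, and $\prod_jN_j\ge e^{-\e n}\De$.
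By Lemma~\ref{nocontr}, $\rho_n\succeq e^{-4\e n}$.

Let $B_j=B(x_j,\rho_j)$. By \eqref{balls}, the inverse branch $g_j$
along the path maps $B_{j+1}$ into $B(x_j,\rho_j/N_j)$. If $N_j>1$, then
$\rho_j|z_j-a_{\a_j}|=e^\e\d_1N_j$. In that case $B_j$ contains a
Euclidean disc about $z_j$ of radius $\asymp N_j$, while $g_j(B_{j+1})$
has bounded diameter. So, for a constant $0<c_2\le1$, at least $c_2N_j$
of the branches $g_j+2\pi il$, $l\in\mathbb Z$, map $B_{j+1}$ into
$B_j$. All these branches have the derivative $1/w$, whose modulus on
$B_{j+1}$ is at least $e^{-\e}/|z_{j+1}|$.

By composition we obtain at least $c_2^Fe^{-\e n}\De$ branches
$g:B_n\to B_0$ of $f^{-n}$, each with
$|g'(z_n)|\ge e^{-\e n}|(f^n)'(z_0)|^{-1}$. We compose them with one
more branch of $f^{-1}$, whose values on $B_0$ have modulus
$\preceq1+|\log|z_0||$. Put
$$
\tilde\ell(z,\a)=\frac{|z-a_\a|}{|z|\,(1+|\log|z||)^2}.
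$$
The resulting branches $\tilde g$ of $f^{-(n+1)}$ satisfy
$$
\tilde g^\#(z_n)\succeq
\frac{e^{-\e n}\,\tilde\ell(x_0)}{\De\,|z_n-a_{\a_n}|}.
$$
Suppose that $x_n$ stays in a compact set, or in the fibre over a good
point. Then Lemma~\ref{chain} applies with $\theta=4\e$ and gives
$$
c_2^F\,\tilde\ell(x_0)^{u_0}\De^{1-u_0}\preceq e^{n(\P(u_0)+O(\sqrt\e))}.
$$
Consequently, for a suitable $\chi'=\chi_*-O(\sqrt\e)$, the function
$$
\Gamma(y)=\sup\,e^{n\chi'}
\big(c_2^F\,\tilde\ell(x_0)^{u_0}\big)^{1/(u_0-1)}\De^{-1}
$$
is bounded on these sets. Here the supremum is over all paths of length
$n\ge0$ that end at $y$. The case $n=0$ shows that $1/\Gamma$ is bounded
on compact sets and that $\Gamma\succeq\ell$ on root levels. So
$V=\om\Gamma^b$ satisfies (V1).

Inequality \eqref{gamma} holds for central transitions, and it holds up
to a constant factor for falling ones. Since $f$ has no poles, the
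falling contribution $F_{u-b}$ in Proposition~\ref{drift} tends to $0$
both at $0$ and at $\infty$. The constant factor therefore only enlarges
the compact set $K$, and (V2) follows.
\end{proof}

\end{document}
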